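\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\title{Subnormal and $k$-hyponormal Toeplitz operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 47B35; Secondary 47B20.}

\keywords{Toeplitz operator, subnormality, $k$-hyponormality, Hardy space, Halmos's Problem 5.}

\begin{abstract}
We characterize the subnormal and the $k$-hyponormal Toeplitz operators on the Hardy space in terms of their symbols, for all bounded measurable symbols. As in Cowen's theorem on hyponormality, the condition is that explicit pointwise inequalities have bounded analytic solutions. For unimodular symbols we also obtain a scalar recursive criterion. It shows that every nonconstant inner function yields a counterexample to Halmos's Problem 5, that every finite Toeplitz matrix is a corner of a subnormal Toeplitz operator, and that the subnormal Toeplitz operators are weakly dense among all Toeplitz operators. The same method disproves a conjecture of Curto, Hwang, Kang and Lee on rational matrix symbols.
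\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

Let $\T$ be the boundary of the unit disk $\D$, let $H^2\subset L^2(\T)$ be the Hardy space, and let $P$ be the orthogonal projection onto $H^2$. Put $H^2_-=L^2\ominus H^2$. For $\phi\in L^\infty=L^\infty(\T)$, multiplication by $\phi$ on $H^2\oplus H^2_-$ takes the form
\begin{equation}\label{block}
M_\phi=\begin{pmatrix} T_\phi & H_{\bar\phi}^*\\ H_\phi & S_\phi\end{pmatrix}.
\end{equation}
Here $T_\phi x=P(\phi x)$ is the Toeplitz operator, $H_\phi x=(I-P)(\phi x)$ is the Hankel operator, and $S_\phi y=(I-P)(\phi y)$ is the dual Toeplitz operator. We use the same notation for matrix-valued symbols. The operator $T_\phi$ is called analytic when $\phi\in H^\infty$. A function is of bounded type when it is a quotient of two $H^\infty$ functions.

A bounded operator $A$ is subnormal if it extends to a normal operator. It is $k$-hyponormal if
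\begin{equation}\label{BH}
\sum_{i,j=0}^k\langle A^jx_i,A^ix_j\rangle\ge 0\qquad\text{for all vectors }x_0,\dots,x_k .
\end{equation}
The case $k=1$ is hyponormality, and subnormality is equivalent to \eqref{BH} for all $k$ \cite{Bram}. Brown and Halmos \cite{BrH} proved that $T_\phi$ is normal exactly when the essential range of $\phi$ lies on a line. Hyponormality is described by the following theorem.

\begin{theorem}[\cite{Cowen88}, \cite{NT}]\label{cowen}
For $\phi\in L^\infty$, the operator $T_\phi$ is hyponormal if and only if there is $\kappa\in H^\infty$ with $\|\kappa\|_\infty\le1$ and $\phi-\kappa\bar\phi\in H^\infty$.
\end{theorem}

Kong, Li, Sun and Zheng \cite{KLSZ} recently found the counterpart of this theorem for dual Toeplitz operators on the orthogonal complement of the Bergman space, and studied subnormality there. Their model is Problem 5 of Halmos \cite{Halmos}, which asks whether a subnormal Toeplitz operator on $H^2$ must be normal or analytic. We return here to the Hardy space.

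The answer to Halmos's problem is affirmative for trigonometric polynomials \cite{IW}. Abrahamse \cite{Ab} proved that it is affirmative whenever $\phi$ or $\bar\phi$ is of bounded type. Cowen and Long \cite{CL} found a counterexample $T_{\psi+\lambda\bar\psi}$, where $\psi$ maps $\D$ conformally onto the interior of an ellipse; see also \cite{Cowen86} and Sun's work \cite{Sun}. As far as we know, all published counterexamples come from these symbols by affine changes and composition with inner functions. The question since then has been which Toeplitz operators are subnormal \cite{CowenSurvey}, \cite{CHL}. A characterization in terms of the symbol is recorded as unknown in \cite{ACHLP}, and \v{C}u\v{c}kovi\'c and Curto \cite{CC} proposed the characterization of $2$-hyponormality as an intermediate goal.

We give both characterizations. For an operator $A$ and a vector $x$, write
$$\beta_n(A,x)=\sum_{j=0}^n(-1)^j\binom nj\|A^jx\|^2 .$$
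We shall use the following theorem of Agler.

\begin{theorem}[\cite{Agler}]\label{agler}
An operator $A$ is a subnormal contraction if and only if $\beta_n(A,x)\ge0$ for all $n\ge1$ and all $x$.
\end{theorem}

Given $\phi\in L^\infty$, define an $n\times(n+1)$ matrix function and a constant diagonal matrix by
$$L_n=\begin{pmatrix}-\phi&1&&\\&\ddots&\ddots&\\&&-\phi&1\end{pmatrix},\qquad
D_n=\operatorname{diag}\Big((-1)^j\binom nj\Big)_{j=0}^n .$$
Scaling does not affect subnormality, so the normalization in our main theorem loses no generality.

\begin{theorem}\label{main}
Let $\phi\in L^\infty$ with $\|\phi\|_\infty<1$. Then $T_\phi$ is subnormal if and only if for every $n\ge1$ there is an $n\times(n+1)$ matrix $K$ with entries in $H^\infty$ such that
\begin{equation}\label{LMI}
D_n+L_n(z)^*K(z)+K(z)^*L_n(z)\ge0\qquad\text{for almost every }z\in\T .
\end{equation}
\end{theorem}

Testing on the vectors $(1,\zeta,\dots,\zeta^n)$ gives an equivalent form of \eqref{LMI}. It says that for almost every $z$ the polynomial
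$$(1-|\zeta|^2)^n+2\operatorname{Re}\Big[\big(\bar\zeta-\overline{\phi(z)}\big)\sum_{i=0}^{n-1}\sum_{j=0}^nK_{ij}(z)\,\bar\zeta^{\,i}\zeta^j\Big]$$
is a sum of squared moduli of analytic polynomials in $\zeta$. A link between such sums of squares and subnormality is known for operators that satisfy polynomial relations \cite{PS}.

The same method treats $k$-hyponormality. Let $F_k$ be the flip $\xi\otimes\eta\mapsto\eta\otimes\xi$ on $\C^{k+1}\otimes\C^{k+1}$, and let $\widetilde L_k=L_k\otimes I_{k+1}$.

\begin{theorem}\label{khyp}
Let $\phi\in L^\infty$ and $k\ge1$. Then $T_\phi$ is $k$-hyponormal if and only if for every $\varepsilon>0$ there is a $k(k+1)\times(k+1)^2$ matrix $K$ with entries in $H^\infty$ such that
$$F_k+\varepsilon I+\widetilde L_k^*K+K^*\widetilde L_k\ge0\qquad\text{almost everywhere on }\T.$$
\end{theorem}

For $k=1$, Cowen's function $\kappa$ supplies such a matrix $K$ (Remark \ref{rem1}). No single value of $k$ detects subnormality of Toeplitz operators \cite{CLL}.

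Theorem \ref{main} does not by itself show how many subnormal Toeplitz operators there are. To see this we use a second criterion, which involves only scalar functions and has an independent proof.

\begin{theorem}\label{unimod}
Let $u\in L^\infty$ be unimodular. Then $T_u$ is subnormal if and only if there is $v\in L^\infty$ such that $T_v$ is subnormal and
\begin{equation}\label{pair}
u+\bar v\in H^\infty,\qquad u\bar v\in H^\infty .
\end{equation}
\end{theorem}

The Cowen--Long operator is a fixed point of this recursion, up to a scalar factor (Remark \ref{rem2}). Starting instead from an analytic $v$ gives many new examples. Fix $0<a<1/3$. The map
$$B(w)=w^2\,\frac{1-aw}{w-a},$$
familiar from circle dynamics, is a real analytic diffeomorphism of $\T$. Let $\gamma:\T\to\T$ be its inverse.

\begin{theorem}\label{inner}
For every nonconstant inner function $\Theta$, the operator $T_{\Theta\circ\gamma}$ is subnormal. It is not normal, and it is not unitarily equivalent to any analytic Toeplitz operator.
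\end{theorem}

The normal and the analytic Toeplitz operators together form a thin, weakly closed set. The next theorem shows that the subnormal ones behave in the opposite way. In particular, no finite set of Fourier coefficients of the symbol can rule out subnormality.

\begin{theorem}\label{dense}
\begin{enumerate}[(i)]
\item For any $c_{-n},\dots,c_n\in\C$ there is a real analytic algebraic function $\phi$ of constant modulus such that $\hat\phi(j)=c_j$ for $|j|\le n$, and $T_\phi$ is subnormal but neither normal nor analytic.
\item Let $f,g\in H^\infty$ with $\frac12\|f\|_\infty+\|g\|_\infty\le\frac13$. Then $f+\bar g$ is the weak-star limit of a sequence of real analytic unimodular symbols of subnormal Toeplitz operators.
\item The subnormal Toeplitz operators are dense in the set of all Toeplitz operators in the weak operator topology.
\end{enumerate}
\end{theorem}

Curto, Hwang, Kang and Lee \cite{CHKL} conjectured that a subnormal Toeplitz operator with a rational matrix symbol is unitarily equivalent to the direct sum of a normal operator and an analytic Toeplitz operator; see also \cite{CHL2}. The idea behind Theorem \ref{unimod} gives a counterexample.

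\begin{theorem}\label{matrix}
Let $\Phi=\frac1{\sqrt2}\begin{pmatrix}z&-z^3\\ \bar z&z\end{pmatrix}$. Then $T_\Phi$ is subnormal, and it is not unitarily equivalent to the direct sum of a normal operator and an analytic block Toeplitz operator.
\end{theorem}

These results have limits. Theorem \ref{main} is an existence criterion, as Theorem \ref{cowen} is, and it does not parametrize the subnormal symbols. In Theorem \ref{unimod} the function $v$ need not be unimodular, so the recursion cannot always be repeated. We also do not settle Cowen's question \cite{CowenSurvey} of which $f\in H^\infty$ admit $\lambda\in(0,1)$ with $T_{f+\lambda\bar f}$ subnormal.

Theorems \ref{main} and \ref{khyp} are proved in Section \ref{sec2}, and the other results in Section \ref{sec3}.

\section{Proof of the main results}\label{sec2}

We need two classical facts about matrix functions.
\begin{itemize}
\item If $W$ is a bounded measurable square matrix function with $W\ge\delta I$ for some $\delta>0$, then $W=O^*O$, where $O$ and $O^{-1}$ have entries in $H^\infty$; see \cite{RR}.
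\item If $\Psi$ is a bounded measurable matrix function, then there is a matrix $G$ with entries in $H^\infty$ such that $\|\Psi-G\|_\infty=\|H_\Psi\|$. This is the Nehari--Page theorem; see \cite[Chapter 2]{Peller}.
\end{itemize}

If $A$ is subnormal and $E$ is the spectral measure of its minimal normal extension, then $\mu_x=\langle E(\cdot)x,x\rangle$ is carried by $\{|\zeta|\le\|A\|\}$, and
\begin{equation}\label{moments}
\|A^jx\|^2=\int|\zeta|^{2j}\,d\mu_x,\qquad \beta_n(A,x)=\int(1-|\zeta|^2)^n\,d\mu_x .
\end{equation}

Powers of $T_\phi$ are hard to compute from the symbol. However, the whole orbit of a vector is cut out by one block Toeplitz operator:
\begin{equation}\label{orbit}
\ker T_{L_n}=\{(x,T_\phi x,\dots,T_\phi^nx):x\in H^2\}.
\end{equation}
Indeed, $(T_{L_n}y)_j=y_{j+1}-T_\phi y_j$ for $y=(y_0,\dots,y_n)$. Solving these equations recursively also shows that $T_{L_n}$ is onto.

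It therefore suffices to decide when a constant Hermitian form is positive on the kernel of a block Toeplitz operator. The next lemma does this. It combines Finsler's penalization argument with the Nehari--Page theorem. It is close in spirit to the lifting theorem of Cotlar and Sadosky \cite{CS} and to the $S$-procedure of Megretski and Treil \cite{MT}.

\begin{lemma}\label{key}
Let $Q$ be a Hermitian $N\times N$ matrix. Let $L$ be a bounded measurable $R\times N$ matrix function such that $T_L:H^2(\C^N)\to H^2(\C^R)$ is onto. Consider the inequality
\begin{equation}\label{cert}
Q+L^*K+K^*L\ge0\qquad\text{almost everywhere on }\T,
\end{equation}
where $K$ is an $R\times N$ matrix with entries in $H^\infty$.
\begin{enumerate}[(a)]
\item If \eqref{cert} has a solution, then $\langle Qy,y\rangle\ge0$ for all $y\in\ker T_L$.
\item If there is $\delta>0$ with $\langle Qy,y\rangle\ge\delta\|y\|^2$ for all $y\in\ker T_L$, then \eqref{cert} has a solution.
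\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $y\in\ker T_L$, then $Ly\in H^2_-(\C^R)$ and $Ky\in H^2(\C^R)$. Hence $\langle Ky,Ly\rangle=0$. Apply \eqref{cert} to $y(z)$ and integrate.

(b) Write $y\in H^2(\C^N)$ as $y'+y''$, with $y'\in\ker T_L$ and $y''\perp\ker T_L$. Since $T_L$ is onto, there is a constant $c>0$ such that $\|y''\|\le c\|T_Ly\|$. With $C=\|Q\|+2\|Q\|^2/\delta$ we have
$$\langle Qy,y\rangle\ge\delta\|y'\|^2-2\|Q\|\,\|y'\|\,\|y''\|-\|Q\|\,\|y''\|^2\ge\tfrac\delta2\|y'\|^2-C\|y''\|^2 .$$
So for $t=c^2(C+\delta/2)$,
$$\langle Qy,y\rangle+t\|T_Ly\|^2\ge\tfrac\delta2\|y\|^2\qquad(y\in H^2(\C^N)).$$
Put $W=Q+tL^*L$. Since $\|Ly\|^2=\|T_Ly\|^2+\|H_Ly\|^2$, we obtain
\begin{equation}\label{weighted}
\langle Wy,y\rangle\ge\tfrac\delta2\|y\|^2+t\|H_Ly\|^2\qquad(y\in H^2(\C^N)).
\end{equation}
The quantities $\langle Wy,y\rangle$ and $\|y\|$ do not change when $y$ is multiplied by $\bar z^{\,j}$, and the vectors obtained in this way are dense in $L^2(\C^N)$. Hence $W\ge\frac\delta2I$ almost everywhere.

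Factor $W=O^*O$, with $O$ and $O^{-1}$ bounded and analytic. Substituting $y=O^{-1}x$ in \eqref{weighted} shows that the Hankel operator with symbol $\sqrt t\,LO^{-1}$ is a contraction. By the Nehari--Page theorem there is a bounded analytic $G$ with $\|\sqrt t\,LO^{-1}-G\|_\infty\le1$. This means that
$$(\sqrt t\,L-GO)^*(\sqrt t\,L-GO)\le O^*O=Q+tL^*L$$
almost everywhere. Expanding the left side and cancelling $tL^*L$ gives
$$Q+\sqrt t\,(L^*GO+O^*G^*L)\ge O^*G^*GO\ge0 .$$
Thus $K=\sqrt t\,GO$ solves \eqref{cert}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
By \eqref{orbit}, the elements of $\ker T_{L_n}$ are the vectors $y=(x,T_\phi x,\dots,T_\phi^nx)$. For such a vector,
$$\langle D_ny,y\rangle=\beta_n(T_\phi,x).$$
If \eqref{LMI} has a solution for every $n$, then all these numbers are nonnegative by Lemma \ref{key}(a). Theorem \ref{agler} shows that $T_\phi$ is subnormal.

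Conversely, let $T_\phi$ be subnormal and put $r=\|\phi\|_\infty<1$. Then $\|y\|^2\le(n+1)\|x\|^2$, so \eqref{moments} gives
$$\langle D_ny,y\rangle\ge(1-r^2)^n\|x\|^2\ge\frac{(1-r^2)^n}{n+1}\|y\|^2 .$$
Lemma \ref{key}(b), with $Q=D_n$ and $L=L_n$, provides a solution of \eqref{LMI}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{khyp}}]
The operator $T_{\widetilde L_k}$ is a direct sum of $k+1$ copies of $T_{L_k}$. So it is onto, and its kernel consists of the arrays $y=(T_\phi^jx_i)_{j,i=0}^k$ with $x_0,\dots,x_k\in H^2$. For such an array, $\langle F_ky,y\rangle$ is the sum in \eqref{BH} with $A=T_\phi$.

If $T_\phi$ is $k$-hyponormal, then $\langle(F_k+\varepsilon I)y,y\rangle\ge\varepsilon\|y\|^2$ on this kernel, and Lemma \ref{key}(b) gives $K$. Conversely, if $K$ exists for every $\varepsilon>0$, then Lemma \ref{key}(a) gives $\langle F_ky,y\rangle\ge-\varepsilon\|y\|^2$ on the kernel. Letting $\varepsilon\to0$ yields \eqref{BH}.
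\end{proof}

\begin{remark}\label{rem1}
\begin{enumerate}[(a)]
\item Suppose $\phi=\kappa\bar\phi+h$, with $\kappa,h\in H^\infty$ and $\|\kappa\|_\infty\le1$. Denote the coordinates of $\C^2\otimes\C^2$ by $x_0,y_0,x_1,y_1$, and put $e_i=y_i-\phi x_i$ and $X=x_0+\bar\phi x_1$. Then
\begin{multline*}
|x_0|^2+2\operatorname{Re}(y_0\bar x_1)+|y_1|^2+2\operatorname{Re}\big[-x_1\bar e_0+(\kappa x_0-hx_1)\bar e_1\big]\\
=(1-|\kappa|^2)|X|^2+|\kappa X+e_1|^2 .
\end{multline*}
This is the inequality of Theorem \ref{khyp} for $k=1$, with $\varepsilon=0$.
\item If $\phi$ is continuous, the entries of $K$ in both theorems can be taken to be polynomials. To see this, apply Lemma \ref{key}(b) to $Q-\frac\delta2I$, and replace $K$ by a Fej\'er mean of high order. By uniform continuity of $L$, the error is eventually smaller than $\delta/2$.
\item Both proofs apply to square matrix symbols, with the entries of $L_n$, $D_n$ and $F_k$ replaced by blocks.
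\end{enumerate}
\end{remark}

\section{Subnormal Toeplitz operators with unimodular symbols}\label{sec3}

Multiplying the matrices in \eqref{block} gives
\begin{equation}\label{HST}
H_{\phi\psi}=H_\phi T_\psi+S_\phi H_\psi .
\end{equation}
In particular, for $t\in H^\infty$,
\begin{equation}\label{HSt}
H_{t\phi}=S_tH_\phi=H_\phi T_t .
\end{equation}
The antilinear isometry $Jy=\bar z\bar y$ interchanges $H^2$ and $H^2_-$, and it satisfies $JS_{\bar v}=T_vJ$. If $u$ is unimodular, then
\begin{equation}\label{defect}
\|x\|^2-\|T_ux\|^2=\|H_ux\|^2\qquad(x\in H^2).
\end{equation}

The next lemma shows that \eqref{pair} lowers the order of Agler's inequalities by one.

\begin{lemma}\label{peel}
Let $u,v\in L^\infty$ satisfy \eqref{pair}, with $u$ unimodular, and put $\Gamma=JH_u$. Then $H_uT_u=S_{\bar v}H_u$ and $\Gamma T_u=T_v\Gamma$. Moreover,
\begin{equation}\label{shift}
\beta_{n+1}(T_u,x)=\beta_n(T_v,\Gamma x)\qquad(n\ge0,\ x\in H^2).
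\end{equation}
\end{lemma}

\begin{proof}
Put $t=u+\bar v\in H^\infty$. Since $u^2-tu=-u\bar v\in H^\infty$, \eqref{HSt} gives $H_{u^2}=S_tH_u$. By \eqref{HST},
$$H_uT_u=H_{u^2}-S_uH_u=S_{\bar v}H_u .$$
Applying $J$ gives $\Gamma T_u=T_v\Gamma$. By Pascal's rule and \eqref{defect},
\begin{align*}
\beta_{n+1}(T_u,x)&=\sum_{j=0}^n(-1)^j\binom nj\big(\|T_u^jx\|^2-\|T_u^{j+1}x\|^2\big)\\
&=\sum_{j=0}^n(-1)^j\binom nj\|\Gamma T_u^jx\|^2=\beta_n(T_v,\Gamma x).\qedhere
\end{align*}
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{unimod}}]
Suppose that \eqref{pair} holds and $T_v$ is subnormal. For $x\in H^2$, the numbers $\|T_v^j\Gamma x\|=\|\Gamma T_u^jx\|$ are bounded in $j$. By \eqref{moments}, the spectral measure of $T_v$ at $\Gamma x$ is therefore carried by $\overline\D$, and $\beta_n(T_v,\Gamma x)\ge0$ for all $n\ge0$. By \eqref{shift} and Theorem \ref{agler}, $T_u$ is subnormal.

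Conversely, let $T_u$ be subnormal. If $u\in H^\infty$, take $v=0$. If $T_u$ is normal, then the essential range of $u$ lies on a line and on $\T$, so it is contained in a set $\{c_1,c_2\}$. Take $\bar v=c_1+c_2-u$. Then $u\bar v=c_1c_2$, and $T_v$ is normal.

In all other cases $u$ is not of bounded type, by Abrahamse's theorem \cite{Ab}. Hence $\ker H_u=\{0\}$. Since $\ker H_u^*=J\ker H_u$, the range of $H_u$ is dense in $H^2_-$.

The next step is the Douglas factorization argument \cite{Douglas} that was used for hyponormality in \cite{Cowen88} and \cite{KLSZ}. By \eqref{defect}, the inequality $\beta_2(T_u,x)\ge0$ says that $\|H_uT_ux\|\le\|H_ux\|$. Together with \eqref{HST}, this gives
$$\|H_{u^2}x\|\le2\|H_ux\|\qquad(x\in H^2).$$
So there is a bounded operator $X$ on $H^2_-$ with $H_{u^2}=XH_u$. By \eqref{HSt},
$$XS_zH_u=H_{u^2}T_z=S_zXH_u ,$$
and therefore $XS_z=S_zX$. Thus $X^*$ commutes with multiplication by $\bar z$ on $H^2_-$, which is a unilateral shift. It follows that $X^*$ is multiplication by $\bar t$ for some $t\in H^\infty$, that is, $X=S_t$.

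Now $H_{u^2}=H_{tu}$, so $u^2-tu\in H^\infty$. Hence \eqref{pair} holds with $\bar v=t-u$. The range of $\Gamma$ is dense in $H^2$, so \eqref{shift} gives $\beta_n(T_v,x)\ge0$ for all $n$ and all $x\in H^2$. By Theorem \ref{agler}, $T_v$ is subnormal.
\end{proof}

\begin{remark}\label{rem2}
\begin{enumerate}[(a)]
\item Lemma \ref{peel} explains the example of Cowen and Long \cite{CL} without weighted shifts. Let $0<\alpha<1$, and let $\psi$ map $\D$ conformally onto the interior of the ellipse $\{\zeta+\alpha\bar\zeta:\zeta\in\T\}$. Then $u=(\psi-\alpha\bar\psi)/(1-\alpha^2)$ is unimodular and $u+\alpha\bar u=\psi$. So \eqref{pair} holds with $v=\alpha u$, and \eqref{shift} becomes
$$\beta_{n+1}(T_u,x)=\sum_{j=0}^n\binom nj(1-\alpha^2)^{n-j}\alpha^{2j}\beta_j(T_u,\Gamma x).$$
All of Agler's inequalities follow by induction.
\item If \eqref{pair} holds with $v\in H^\infty$ and $\|v\|_\infty<1$, a normal extension can be written down. For $x\in H^2$ put $y=H_ux$ and $\xi=x-y/(u-\bar v)$. By Lemma \ref{peel}, replacing $x$ by $T_ux$ multiplies $y$ by $\bar v$ and $\xi$ by $u$. Hence $\|T_u^nx\|\to\|\xi\|$, and iterating \eqref{defect} gives
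$$\|x\|^2=\|\xi\|^2+\sum_{j\ge0}\|\bar v^{\,j}y\|^2=\|\xi\|^2+\Big\|\frac{y}{\sqrt{1-|v|^2}}\Big\|^2 .$$
So $T_u$ is unitarily equivalent to a restriction of $M_u\oplus M_{\bar v}$.
\end{enumerate}
\end{remark}

We now construct solutions of \eqref{pair}. Put $b(w)=(w-a)/(1-aw)$, so that $B=w^2/b$. On $\T$,
$$\frac{wB'(w)}{B(w)}=2-\frac{1-a^2}{|w-a|^2}\ge2-\frac{1+a}{1-a}>0 .$$
As $B$ has winding number one, it is a diffeomorphism of $\T$. Its inverse $\gamma$ extends conformally to a neighborhood of $\T$, and it sends the points of $\D$ near $\T$ into $\D$.

Consider the equation
\begin{equation}\label{cubic}
w^2=z\,b(w),
\end{equation}
which is a cubic in $w$. By Rouch\'e's theorem it has two roots $w_1(z),w_2(z)$ in $\D$ when $|z|<1$, and one root in $\D$ when $|z|>1$. When $|z|=1$, its only root on $\T$ is the simple root $\gamma(z)$. The other two roots are exchanged by $w\mapsto1/\bar w$, so again exactly one root lies in $\D$.

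For $|z|\ge1$, call the root in $\D$ $\omega(z)$. It is simple, so $\omega$ is holomorphic in a neighborhood of $\{1\le|z|\le\infty\}$, with $\omega(\infty)=a$. For $z\in\D$ close to $\T$, the roots $w_1(z),w_2(z)$ are $\gamma(z)$ and $\omega(z)$. For $m\ge1$ let
$$Z_m=\{(z,w):z\ne0,\ |w|<1,\ w^2=z^mb(w)\}.$$

\begin{lemma}\label{surface}
Let $U$ be holomorphic in a neighborhood of $Z_m$ in $\C^2$ and bounded on $Z_m$. Then
$$u(z)=\lim_{r\to1^-}U\big(rz,\gamma(r^mz^m)\big)$$
exists for almost every $z\in\T$. The function $v$ defined on $\T$ by $\overline{v(z)}=U(z,\omega(z^m))$ is continuous and belongs to $H^\infty$, and \eqref{pair} holds. In particular, if $u$ is unimodular, then $T_u$ is subnormal.
\end{lemma}

\begin{proof}
The function $V(z)=U(z,\omega(z^m))$ is holomorphic near $\{1\le|z|<\infty\}$ and bounded on that set. So $v=\overline V|_\T$ is continuous and lies in $H^\infty$.

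For $0<|z|<1$, let $s(z)$ and $p(z)$ be the sum and the product of the two numbers $U(z,w_i(z^m))$, $i=1,2$. These functions are single valued and bounded. They are holomorphic outside the finite set where \eqref{cubic}, with $z^m$ in place of $z$, has a multiple root. Hence they extend to functions in $H^\infty$. For $z\in\D$ close to $\T$,
$$s(z)=U(z,\gamma(z^m))+V(z),\qquad p(z)=U(z,\gamma(z^m))\,V(z).$$
Taking radial limits shows that $u$ exists, and that $u+\bar v=s$ and $u\bar v=p$. Since $T_v$ is analytic, the last assertion follows from Theorem \ref{unimod}.
\end{proof}

Take $m=1$ and $U(z,w)=F(w)$, where $F\in H^\infty$. As $r\to1^-$, the point $\gamma(rz)$ tends to $\gamma(z)$ nontangentially. Also $\gamma$ preserves null sets. So $u=F\circ\gamma$ almost everywhere, and
\begin{equation}\label{split}
F\circ\gamma=s_F-F\circ\omega,\qquad\text{where }s_F=F(w_1)+F(w_2)\in H^\infty .
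\end{equation}
Since $w_1(0)=w_2(0)=0$ and $\omega(\infty)=a$, the mean value of $F\circ\gamma$ is
\begin{equation}\label{mean}
\widehat{F\circ\gamma}(0)=2F(0)-F(a).
\end{equation}

\begin{proof}[{\bf Proof of Theorem \ref{inner}}]
The function $u=\Theta\circ\gamma$ is unimodular, so $T_u$ is subnormal by Lemma \ref{surface}. If $T_u$ were normal, then $u$ would take at most two values. Then $\Theta$ would be constant on a set of positive measure in $\T$, and hence constant.

We have $H_u=-H_{\bar v}$, where $\bar v=\Theta\circ\omega$. The function $v\in H^\infty$ is continuous and nonconstant, so $H_u$ is compact and nonzero. By \eqref{defect}, $I-T_u^*T_u$ is compact and nonzero. For $g\in H^\infty$, on the other hand, $I-T_g^*T_g=T_{1-|g|^2}$ is a Toeplitz operator, and a compact Toeplitz operator is zero. So $T_u$ is not unitarily equivalent to $T_g$.
\end{proof}

\begin{remark}
\begin{enumerate}[(a)]
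\item The symbols obtained from the ellipse all satisfy $\phi-\lambda\bar\phi\in H^\infty$ for a constant $\lambda$. This fails for $u=\Theta\circ\gamma$ whenever $\Theta(0)=0$. Indeed, it would give $(\lambda+u\bar v)\bar u\in H^\infty$. By Abrahamse's theorem $\bar u$ is not of bounded type, so $u\bar v=-\lambda$. But $u\bar v=\Theta(w_1)\Theta(w_2)$ vanishes at $0$ and is not identically zero.
\item The construction is simplest on the Hardy space of the upper half-plane $\C_+$. A point of $\C_+$ has two cube roots in $\C_+$, and a point of the lower half-plane has one. The proof of Lemma \ref{surface} then shows that $\Theta(\sqrt[3]{x})$, with the real cube root, is the symbol of a subnormal Toeplitz operator for every inner function $\Theta$ on $\C_+$. Taking $\Theta(w)=(w-i)/(w+i)$ and making an affine change, we see that
$$\phi(x)=\frac1{\sqrt[3]{x}+i}$$
is a counterexample to Halmos's problem.
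\end{enumerate}
\end{remark}

In the next proof we use a classical device from the approximation of bounded functions by inner functions: if $|\vartheta|=1$ and $|F|<c$, then $(F+c\vartheta)/(c+\vartheta\bar F)$ is unimodular.

\begin{proof}[{\bf Proof of Theorem \ref{dense}}]
(i) For $F\in H^\infty$ let $\Lambda F=(\widehat{F\circ\gamma}(j))_{|j|\le n}$. Put $\vartheta=w^{2n+1}b^{n+1}$. By \eqref{cubic}, $|w_i(z)|^2\le|z|$ and $b(\omega(z))=\omega(z)^2/z$. This gives two facts:
\begin{itemize}
\item if $w^{2n+1}$ divides $F$, then $s_F=O(z^{n+1})$ at $0$;
\item if $b^{n+1}$ divides $F$, then $F\circ\omega=O(z^{-n-1})$ at $\infty$.
\end{itemize}
By \eqref{split}, $\Lambda$ therefore annihilates $\vartheta H^\infty$. Equation \eqref{cubic} also gives
\begin{align*}
s_F&=2(-a)^{n+1+j}z^j+O(z^{j+1})&&\text{for }F=w^{2j}b^{n+1},\quad 0\le j\le n,\\
F\circ\omega&=a^{2n+1+2j}z^{-j}+O(z^{-j-1})&&\text{for }F=w^{2n+1}b^j,\quad 1\le j\le n .
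\end{align*}
On these $2n+1$ functions, $\Lambda$ is given by two triangular blocks with nonzero diagonals. So some linear combination $F$ of them satisfies $\Lambda F=(c_j)_{|j|\le n}$.

The function $F^\sharp=\vartheta\bar F$ on $\T$ is a linear combination of products of nonnegative powers of $w$ and $b$. Hence it is a rational function in $H^\infty$, with the same norm as $F$. Choose $c>\|F\|_\infty$ and put
$$\Theta=\frac{F+c\,\vartheta^2}{c+\vartheta F^\sharp}.$$
This rational function is holomorphic on $\overline\D$ and unimodular on $\T$. It has zeros in $\D$, by Rouch\'e's theorem. So it is a nonconstant finite Blaschke product. Furthermore,
$$c\,\Theta-F=\vartheta\,\frac{c^2\vartheta-FF^\sharp}{c+\vartheta F^\sharp}\in\vartheta H^\infty .$$
Thus $\phi=c\,\Theta\circ\gamma$ has the prescribed Fourier coefficients. It is real analytic and algebraic, and Theorem \ref{inner} gives the remaining assertions.

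(ii) The unit ball of $L^\infty$ is weak-star metrizable. Passing to Fej\'er means and multiplying by constants slightly less than one, we may assume that $f$ and $g$ are polynomials of degree at most $d$ and that the hypothesis holds with strict inequality. Choose $a<1/3$ so close to $1/3$ that the polynomials $p=-f/(2a)$ and $q=-g/a$ satisfy
$$\rho:=\|p\|_\infty+\|q\|_\infty<1 .$$
For a polynomial $h$, write $h^\flat(z)=\overline{h(1/\bar z)}$. Put $\vartheta=wb(w)$ and
$$\Psi=p(z)b(w)+q^\flat(z)w,\qquad \Psi^\sharp=p^\flat(z)w+q(z)b(w),\qquad U=\frac{\Psi+\vartheta^2}{1+\vartheta\Psi^\sharp}.$$
On $\T\times\overline\D$ we have $|\Psi|,|\Psi^\sharp|\le\rho$, and on $\T^2$ we have $\Psi^\sharp=\vartheta\overline\Psi$. So $U$ is holomorphic near $\T\times\overline\D$ and unimodular on $\T^2$.

Let $m>2d$ and $(z,w)\in Z_m$. If $|z|\le1$, then $|w|\le|z|^{m/2}\le|z|^d$. If $|z|\ge1$, then $|b(w)|\le|z|^{-m}\le|z|^{-d}$. A polynomial $h$ of degree at most $d$ satisfies
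$$|h(z)|\le\|h\|_\infty\max(1,|z|)^d,\qquad |h^\flat(z)|\le\|h\|_\infty\max(1,|z|^{-1})^d .$$
Hence $|h(z)b(w)|\le\|h\|_\infty$ and $|h^\flat(z)w|\le\|h\|_\infty$ on $Z_m$. It follows that $|\Psi|,|\Psi^\sharp|\le\rho$ on $Z_m$, so $U$ satisfies the hypotheses of Lemma \ref{surface}. Thus
$$u_m(z)=U(z,\gamma(z^m))$$
is a real analytic unimodular function, and $T_{u_m}$ is subnormal.

For a continuous function $Y$ on $\T^2$, the functions $Y(z,z^m)$ converge weak-star, as $m\to\infty$, to the mean of $Y(z,\cdot)$. For monomials this is the Riemann--Lebesgue lemma, and the general case follows by uniform approximation. We apply this to $Y(z,\eta)=U(z,\gamma(\eta))$ and compute the mean from \eqref{mean}. Since $\vartheta$ vanishes at $0$ and at $a$, the weak-star limit of $u_m$ is
$$2U(z,0)-U(z,a)=2\Psi(z,0)-\Psi(z,a)=-2a\,p(z)-a\,\overline{q(z)}=f(z)+\overline{g(z)} .$$

(iii) The set of symbols of subnormal Toeplitz operators is invariant under scalar multiplication. By (ii), its weak-star closure contains all trigonometric polynomials, so it is all of $L^\infty$. The map $\phi\mapsto T_\phi$ is continuous from the weak-star topology to the weak operator topology, and the assertion follows.
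\end{proof}

\begin{remark}
The constant $1/3$ in (ii) cannot be replaced by $1$. If unimodular functions $u_m$ converge weak-star to $\bar z$, then they converge in $L^2$, so $T_{u_m}\to T_{\bar z}$ strongly. If all $T_{u_m}$ were subnormal, Agler's inequalities would pass to the limit. But $T_{\bar z}$ is not subnormal.
\end{remark}

\begin{proof}[{\bf Proof of Theorem \ref{matrix}}]
Write $T=T_\Phi$. The matrix $\Phi(z)$ is unitary for $z\in\T$. So for $x=(x_1,x_2)\in H^2(\C^2)$,
$$\beta_1(T,x)=\|H_\Phi x\|^2=\tfrac12|x_1(0)|^2 .$$
The first coordinate of $Tx$ is $(zx_1-z^3x_2)/\sqrt2$, which vanishes at $0$. Since
$$\beta_{n+1}(T,x)=\beta_n(T,x)-\beta_n(T,Tx),$$
induction gives $\beta_n(T,x)=\frac12|x_1(0)|^2$ for all $n\ge1$. By Theorem \ref{agler}, $T$ is subnormal. Moreover, $I-T^*T$ has rank one, and its range is spanned by the constant function $e=(1,0)$.

Suppose that $T$ is unitarily equivalent to $N\oplus T_G$, with $N$ normal and $G$ analytic. Then $I-T_G^*T_G=T_{I-G^*G}$ is a Toeplitz operator of finite rank, so it is zero. Hence $e$ lies in the summand on which $T$ is normal, and $\|Te\|=\|T^*e\|$. However, $Te=(z,0)/\sqrt2$, while $T^*e=P(\bar z,-\bar z^3)/\sqrt2=0$. This contradiction proves the theorem.
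\end{proof}

\begin{thebibliography}{99}

\bibitem{ACHLP} M. Abhinand, R. E. Curto, I. S. Hwang, W. Y. Lee and T. Prasad, \emph{Subnormal block Toeplitz operators}, arXiv:2605.02186.

\bibitem{Ab} M. B. Abrahamse, \emph{Subnormal Toeplitz operators and functions of bounded type}, Duke Math. J. \textbf{43} (1976), 597--604.

\bibitem{Agler} J. Agler, \emph{Hypercontractions and subnormality}, J. Operator Theory \textbf{13} (1985), 203--217.

\bibitem{Bram} J. Bram, \emph{Subnormal operators}, Duke Math. J. \textbf{22} (1955), 75--94.

\bibitem{BrH} A. Brown and P. R. Halmos, \emph{Algebraic properties of Toeplitz operators}, J. Reine Angew. Math. \textbf{213} (1963/64), 89--102.

\bibitem{CS} M. Cotlar and C. Sadosky, \emph{On the Helson--Szeg\H{o} theorem and a related class of modified Toeplitz kernels}, Proc. Sympos. Pure Math. \textbf{35}, Part 1, Amer. Math. Soc., 1979, 383--407.

\bibitem{Cowen86} C. C. Cowen, \emph{More subnormal Toeplitz operators}, J. Reine Angew. Math. \textbf{367} (1986), 215--219.

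\bibitem{Cowen88} C. C. Cowen, \emph{Hyponormality of Toeplitz operators}, Proc. Amer. Math. Soc. \textbf{103} (1988), 809--812.

\bibitem{CowenSurvey} C. C. Cowen, \emph{Hyponormal and subnormal Toeplitz operators}, Surveys of Some Recent Results in Operator Theory I, Pitman Res. Notes Math. \textbf{171}, Longman, 1988, 155--167.

\bibitem{CL} C. C. Cowen and J. J. Long, \emph{Some subnormal Toeplitz operators}, J. Reine Angew. Math. \textbf{351} (1984), 216--220.

\bibitem{CC} \v{Z}. \v{C}u\v{c}kovi\'c and R. E. Curto, \emph{A new necessary condition for the hyponormality of Toeplitz operators on the Bergman space}, arXiv:1610.09596.

\bibitem{CHKL} R. E. Curto, I. S. Hwang, D.-O. Kang and W. Y. Lee, \emph{Subnormal and quasinormal Toeplitz operators with matrix-valued rational symbols}, Adv. Math. \textbf{255} (2014), 562--585.

\bibitem{CHL} R. E. Curto, I. S. Hwang and W. Y. Lee, \emph{Which subnormal Toeplitz operators are either normal or analytic?}, arXiv:1201.5974.

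\bibitem{CHL2} R. E. Curto, I. S. Hwang and W. Y. Lee, \emph{Operator-valued rational functions}, arXiv:2110.11863.

\bibitem{CLL} R. E. Curto, S. H. Lee and W. Y. Lee, \emph{A new criterion for $k$-hyponormality via weak subnormality}, Proc. Amer. Math. Soc. \textbf{133} (2005), 1805--1816.

\bibitem{Douglas} R. G. Douglas, \emph{On majorization, factorization, and range inclusion of operators on Hilbert space}, Proc. Amer. Math. Soc. \textbf{17} (1966), 413--415.

\bibitem{Halmos} P. R. Halmos, \emph{Ten problems in Hilbert space}, Bull. Amer. Math. Soc. \textbf{76} (1970), 887--933.

\bibitem{IW} T. It\^o and T. K. Wong, \emph{Subnormality and quasinormality of Toeplitz operators}, Proc. Amer. Math. Soc. \textbf{34} (1972), 157--164.

\bibitem{KLSZ} L. Kong, Y. Li, D. Sun and D. Zheng, \emph{Hyponormal and subnormal dual Toeplitz operators}, arXiv:2610.34017.

\bibitem{MT} A. Megretski and S. Treil, \emph{Power distribution inequalities in optimization and robustness of uncertain systems}, J. Math. Systems Estim. Control \textbf{3} (1993), 301--319.

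\bibitem{NT} T. Nakazi and K. Takahashi, \emph{Hyponormal Toeplitz operators and extremal problems of Hardy spaces}, Trans. Amer. Math. Soc. \textbf{338} (1993), 753--767.

\bibitem{Peller} V. V. Peller, \emph{Hankel Operators and Their Applications}, Springer, New York, 2003.

\bibitem{PS} M. Putinar and C. Scheiderer, \emph{Quillen property of real algebraic varieties}, M\"unster J. Math. \textbf{7} (2014), 671--696.

\bibitem{RR} M. Rosenblum and J. Rovnyak, \emph{Hardy Classes and Operator Theory}, Oxford Univ. Press, New York, 1985.

\bibitem{Sun} S. Sun, \emph{On Toeplitz operators in the $\Theta$-class}, Sci. Sinica Ser. A \textbf{28} (1985), 235--241.

\end{thebibliography}

\end{document}
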